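\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\hemb}{\overline{Emb}_d}
\newcommand{\rank}{\operatorname{rank}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Factorial growth in the homology of long knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Turchin proved that the rational homology and homotopy of the spaces of long
knots grow at least exponentially. We show that in complexity $j$ their ranks
equal $j!$ up to an exponential factor, and that almost all of the homotopy lies
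at a distance proportional to $j$ from both the lowest and the highest possible
degree. The main tool is an upper bound in each separate degree, obtained from
graph-complexes with marked disjoint cycles. In the lowest degree it says that
the space of Vassiliev invariants of order at most $n$ has dimension at most
$n!/((1+o(1))\log n)^n$. This improves Zagier's bound by a super-exponential
factor. We also find the asymptotics of the Euler characteristics of the Hodge
splitting in even loop orders, uniformly in the Hodge degree.
\end{abstract}

\maketitle
\tableofcontents

\section*{Plan of the paper. Main results}

Let $\hemb$, $d\geq4$, be the space of long knots in $\R^d$ modulo immersions.
In~\cite{T} Turchin split its rational homology and homotopy by complexity and
Hodge degree, computed the Euler characteristics of the summands, and deduced
that the ranks grow at least exponentially. We sharpen this growth theorem.

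A homogeneous class of complexity $j$ has degree $j(d-3)+k$ for some $k\geq0$,
called its \emph{defect}. Let $h_{j,k}$ and $p_{j,k}$ be the ranks of the
homology and of the homotopy in complexity $j$ and defect $k$. Put
$h_j=\sum_kh_{j,k}$ and $p_j=\sum_kp_{j,k}$.

\begin{mainthm}
There are absolute constants $C$ and $\alpha>0$ with the following properties.

{\rm(a)} For all large $j$,
$$
\frac{(j-1)!}{(2\pi)^j}\leq p_j\leq h_j\leq C^jj!.
$$

{\rm(b)} As $j\to\infty$, uniformly in $k$,
$$
h_{j,k}\leq e^{C\sqrt{jk}+o(j)}\Bigl(k+\frac{j}{e\log j}\Bigr)^j.
$$

{\rm(c)} The defects $k$ outside the interval $[\alpha j,\frac{17}{18}j]$
contribute an exponentially small proportion of $p_j$.

{\rm(d)} As $n\to\infty$ through all integers,
$$
\frac{1-o(1)}{d-2-\frac1{18}}\leq
\frac{\log\rank H_n(\hemb,\Q)}{n\log n}\leq\frac{1+o(1)}{d-3}.
$$
The same bounds hold with $\pi_{\leq n}(\hemb)\otimes\Q$ in place of
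$H_n(\hemb,\Q)$.
\end{mainthm}

The central assertion is (b). For $k=0$ it gives a new upper bound on the number
of Vassiliev invariants, Corollary~\ref{c:vas}.

The paper has three parts. Part~1 recalls the graph-complexes and the known
estimates. Part~2 proves (b), restated there as Theorem~\ref{t:upper}. Part~3
finds the asymptotics of the Euler characteristics, Theorem~\ref{t:chi}, and
combines it with (b) to prove the remaining assertions. The last section says
what is left open.

\part{Introduction}

\section{Graph-complexes for $\hemb$}\label{s:graphs}

All vector spaces are over $\Q$. We consider finite graphs, possibly empty or
disconnected, with loops and multiple edges allowed. Each vertex is either
univalent (\emph{external}) or of valence at least three (\emph{internal}), and
each component must contain an external vertex. External vertices, internal
vertices and edges have degrees $-1$, $-d$ and $d-1$. An orientation is an
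ordering of all these, together with a direction on each edge. Reordering gives
the Koszul sign, and reversing an edge gives $(-1)^d$.

Let $D$ be the span of oriented graphs. Its differential is the sum of all
\emph{expansions}, which replace an internal vertex by two internal vertices
joined by a new edge. Let $P\subset D$ be spanned by the connected graphs.

\begin{thm}[{Turchin \cite[Theorem~8.2, Corollary~1.3]{T}}]\label{t:T}
One has $H_*(D)\cong H_*(\hemb,\Q)$ and $H_*(P)\cong\pi_*(\hemb)\otimes\Q$.
The former is a free graded commutative algebra on the latter.
\end{thm}

Suppose a graph has $E$ edges, $V$ internal vertices and $i$ external vertices.
Its Hodge degree is $i$, its complexity is $j=E-V$, and its defect is
$$
k=\sum_{v\text{ internal}}(\operatorname{val}v-3)=2j-V-i.
$$
Its degree is $j(d-3)+k$. Note that $V\leq2j$ and $k\leq2j$. A connected graph
has \emph{loop order} $g=j-i+1$. The differential preserves $i$ and $j$ and
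lowers $k$ by one. The numbers $h_{j,k}$ and $p_{j,k}$ depend only on the parity
of $d$.

Large defects are easily controlled by the cosimplicial model.

\begin{lemma}\label{l:high}
For $0\leq k<j$ one has $p_{j,k}\leq(j-k)^j$. For $k\geq j$ one has $p_{j,k}=0$.
\end{lemma}

\begin{proof}
The homotopy is also computed by the normalized complex of the rational homotopy
groups of configuration spaces of points in $\R^d$. There the complexity is the
bracket length; see \cite[Section~2 and Proposition~9.4]{T} and~\cite{SS}. The
$n$-th normalized term lies in the kernel of the map forgetting the last point.
This kernel is the rational homotopy of a wedge of $n-1$ spheres $S^{d-1}$, a
free graded Lie algebra on $n-1$ generators. Its brackets of length $j$ span a
space of dimension at most $(n-1)^j$. They contribute to the degree
$j(d-2)+1-n$, that is, to the defect $j+1-n$.
\end{proof}

\section{Known estimates}\label{s:known}

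The exponential lower bounds of \cite[Section~17]{T} come from evaluating the
generating function of Euler characteristics at $x=-1$, where $x$ records the
Hodge degree. Later Borinsky~\cite{Bo} found the asymptotics of the Euler
characteristic of Kontsevich's graph-complex without external vertices. Up to an
exponential factor it is $g^g$ in even loop order $g$, and $g^{g/2}$ in odd loop
order. By Turchin and Willwacher~\cite{TW}, the homology of that complex is a
summand of $H_*(P)$ in Hodge degree one. Thus a factorial lower bound in even
complexities already follows from \cite{Bo,TW}. A bound $C^jj!$ from above can
also be obtained by counting generators. These arguments do not separate the
factorial part of the homology from the bottom degree.

For odd $d$ the defect zero part of $H_*(D)$ is the space of uni-trivalent graphs
modulo $AS$ and $IHX$. By Bar-Natan~\cite{BN} it is isomorphic to the space of
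chord diagrams modulo the four-term relation, so $h_{n,0}$ bounds the number of
Vassiliev invariants of order exactly $n$. The successive upper bounds for this
number are due to Chmutov--Duzhin, Ng, Stoimenow, Bollob\'as--Riordan and Zagier;
see \cite[Section~14.5]{CDM}. The best one known to us is Zagier's~\cite{Za},
$$
O\bigl(\sqrt n\,(6/\pi^2)^n\,n!\bigr).
$$
It exceeds the lower bound in (a). It therefore leaves open whether chord
diagrams alone are as numerous as the classes forced by the Euler
characteristic. The known lower bound for primitive Vassiliev invariants is
$e^{c\sqrt n}$ for every $c<\pi\sqrt{2/3}$, due to Dasbach~\cite{Da}.

\part{Graph-complexes with marked cycles}

\section{The upper bound. Vassiliev invariants}\label{s:upper}

\begin{thm}\label{t:upper}
There is an absolute constant $C$ such that, as $j\to\infty$, uniformly in $k$,
$$
h_{j,k}\leq e^{C\sqrt{jk}+o(j)}\Bigl(k+\frac{j}{e\log j}\Bigr)^j.
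$$
\end{thm}

\begin{cor}\label{c:vas}
The space of rational Vassiliev invariants of order at most $n$ of knots in
$\R^3$ has dimension at most
$$
\Bigl(\frac{(1+o(1))\,n}{e\log n}\Bigr)^n=\frac{n!}{((1+o(1))\log n)^n}.
$$
\end{cor}

\begin{proof}
By~\cite{BN} this dimension is at most $\sum_{j\leq n}h_{j,0}$, taken for odd $d$.
\end{proof}

The idea is easiest to see in defect zero. Choose in a uni-trivalent graph as
many disjoint cycles as possible, say $r$. What remains is a forest. Modulo graphs
in which the chosen cycles are shorter, the edges attached to each cycle commute.
So we only need to record a forest whose leaves are colored by the $r$ cycles or
by the external vertices. Up to renaming the cycles there are about $r^j/r!$
independent such forests, and this is largest for $r\approx j/\log j$.
Sections~\ref{s:marked}--\ref{s:count} carry out this argument in all defects.

Several ingredients are borrowed. The commutation of edges along a cycle is the
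Poincar\'e--Birkhoff--Witt argument of~\cite{BN}. The description of edges
attached to a subgraph by its cohomology appears in~\cite{MO,TW}. Chains of core
subgraphs occur in the bordification of outer space by Bestvina and
Feighn~\cite{BF}. The additional step here is to mark many disjoint cores at once
and to use the symmetry that permutes them.

\section{Marked graphs}\label{s:marked}

A \emph{cycle} of a graph $\Gamma$ is a subgraph homeomorphic to a circle. A
\emph{core} is a non-empty union of cycles, and its \emph{rank} is its first
Betti number. A core $\gamma$ is determined by the subspace
$H_1(\gamma)\subset H_1(\Gamma)$. Two cores are \emph{disjoint} if they have no
common vertex.

Let $\Gamma'$ be an expansion of $\Gamma$, and let $\Gamma'\to\Gamma$ collapse
the new edge. The \emph{lift} of a core $\gamma$ is the union $\gamma'$ of all
cycles in its preimage. It consists of the edges of $\gamma$ and possibly the new
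edge. It is the unique core whose first homology corresponds to $H_1(\gamma)$
under $H_1(\Gamma')\cong H_1(\Gamma)$. Hence lifting preserves ranks, strict
inclusions and disjointness, and it is compatible with iterated expansions.

\begin{definition}
An \emph{$r$-marking} of $\Gamma$ is a sequence of $r$ chains of cores
$$
\gamma_a^0\subsetneq\gamma_a^1\subsetneq\dots\subsetneq\gamma_a^{q_a},
\qquad q_a\geq0,\quad a=1,\dots,r,
$$
whose \emph{tops} $\gamma_a=\gamma_a^{q_a}$ are pairwise disjoint.
\end{definition}

The $r$-markings are the cells of a subcomplex of the $r$-th power of the order
complex of the poset of cores. An expansion induces an inclusion of these cell
complexes. Let $X_r$ be the resulting total complex. It is spanned by oriented
$r$-marked graphs up to isomorphism. Its differential is the sum of the
expansions, with the marking lifted, and of the cellular boundary, which omits
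one core from a chain of length $q_a>0$. The defect of a marked graph is the
defect of the graph plus $q_1+\dots+q_r$. We have $X_0=D$, and $X_r$ vanishes in
complexity $j$ when $r>2j$.

The group $S_r$ acts on $X_r$ by permuting the chains, with Koszul signs. Define
$\varepsilon_r\colon X_r\to D$ to forget the marking if all $q_a=0$, and to be
zero otherwise. This is an $S_r$-invariant chain map.

Let $Z_r\subset X_r$ be spanned by the marked graphs that have a cycle disjoint
from all the tops. Such a cycle persists under both parts of the differential,
so $Z_r$ is a subcomplex. Put $Y_r=X_r/Z_r$.

\begin{lemma}\label{l:forget}
Let $\varphi\colon X_{r+1}\to Z_r$ erase the last chain if $q_{r+1}=0$, and be
zero otherwise. Then $\varphi$ is a quasi-isomorphism, and
$\varepsilon_r\varphi=\varepsilon_{r+1}$.
\end{lemma}

\begin{proof}
Filter both complexes by the defect of the graph plus $q_1+\dots+q_r$. The
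associated graded map is a direct sum over the $r$-marked graphs occurring in
$Z_r$. For each of them, consider the poset of cores disjoint from its tops, and
the augmentation of the chain complex of this poset. The corresponding summand is
this augmentation, tensored with the orientation line and passed to coinvariants
of a finite automorphism group. The poset is non-empty and has a largest element,
the union of all its members. So it is contractible, and the summand is a
quasi-isomorphism. The last identity is immediate.
\end{proof}

We write $H_{j,k}$ for homology in complexity $j$ and defect $k$.

\begin{prop}\label{p:tower}
One has $h_{j,k}\leq\sum_{r=0}^{2j}\dim H_{j,k}(Y_r)^{S_r}$.
\end{prop}

\begin{proof}
Let $I_r\subset H_{j,k}(D)$ be the image of $H_{j,k}(X_r)$ under $\varepsilon_r$.
Then $I_0=H_{j,k}(D)$ and $I_{2j+1}=0$. By Lemma~\ref{l:forget} the image of
$H_{j,k}(Z_r)$ is $I_{r+1}$. Hence $\varepsilon_r$ induces an $S_r$-invariant
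surjection
$$
\operatorname{coker}\bigl(H_{j,k}(Z_r)\to H_{j,k}(X_r)\bigr)\longrightarrow
I_r/I_{r+1}.
$$
Its source is an $S_r$-submodule of $H_{j,k}(Y_r)$. Over $\Q$ this gives
$\dim I_r/I_{r+1}\leq\dim H_{j,k}(Y_r)^{S_r}$. Now sum over $r$.
\end{proof}

\section{The homology of $Y_r$}\label{s:Y}

\subsection{A filtration}
Consider a marked graph with no cycle disjoint from the tops. The
\emph{skeleton} $\bar\gamma_a$ is obtained from $\gamma_a$ by erasing the
vertices that are bivalent in $\gamma_a$. Each of its components is a circle or a
graph with all valences at least three. A \emph{leg} is a half-edge at a vertex
of a top which does not belong to that top. Detaching all legs and deleting the
tops leaves a forest, whose leaves are the legs and the external vertices.

Let $b_a$ be the rank of $\gamma_a$, and $b=\sum_ab_a$. Let $c$ be the total
number of components of the tops, and $m$ the number of legs. Let $\delta$ be the
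sum of $\operatorname{val}-3$ over all vertices of the skeleta. Counting edges
minus internal vertices gives
\begin{equation}\label{e:j}
j=b-c+\sum_{\text{trees }T}(\text{number of leaves of }T-1).
\end{equation}

\begin{lemma}\label{l:filt}
Each term of the differential of $Y_r$ either lowers $(b,\delta,m)$
lexicographically, or preserves the skeleta and $m$. The terms of the second kind
are:

{\rm(1)} omissions of a core other than a top;

{\rm(2)} expansions of a vertex of a top in which one of the new vertices
receives exactly one half-edge of that top;

{\rm(3)} expansions of a vertex of the forest.
\end{lemma}

\begin{proof}
Omitting a top lowers $b$. All other terms preserve $b$, and the claim is clear
for (1) and (3). Expand a vertex of a top, and suppose that the two new vertices
receive $s\geq s'$ of its half-edges in the top.

If $s'=0$, the skeleton is unchanged. At least two legs are replaced by one, so
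$m$ drops. If $s'=1$, the new edge belongs to the lifted top and has an endpoint
that is bivalent there. The skeleton and $m$ are unchanged.

Let $s'\geq2$. The old vertex contributes $s+s'-3$ to $\delta$. If the new edge
belongs to the lift, the new vertices contribute $(s-2)+(s'-2)$. Otherwise they
contribute $\max(s-3,0)+\max(s'-3,0)$, which is no larger. In both cases $\delta$
drops.
\end{proof}

This gives an $S_r$-invariant filtration, finite in each complexity. Since the
representations of $S_r$ are semisimple,
\begin{equation}\label{e:gr}
\dim H_{j,k}(Y_r)^{S_r}\leq\dim H_{j,k}(\operatorname{gr}Y_r)_{S_r}.
\end{equation}

\subsection{The associated graded complex}
Fix the isomorphism types of the skeleta and the number $m$, and label the legs.
The three kinds of terms in Lemma~\ref{l:filt} act independently. Up to an
orientation line, the corresponding part of $\operatorname{gr}Y_r$ is obtained
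from
$$
W(\bar\gamma_1)\otimes\dots\otimes W(\bar\gamma_r)\otimes L_m\otimes F_m
$$
in two steps. One takes coinvariants of the finite group that relabels the legs
and acts by symmetries of the skeleta. One then keeps the direct summand in which
every component of the graph has an external vertex. We describe the factors and
their homology.

\smallskip
\emph{The chains.} The complex $W(\bar\gamma_a)$ is spanned by the chains of cores
with top $\bar\gamma_a$, with differential (1). The cores of $\bar\gamma_a$,
together with the empty set, are the complements of the flats of its cographic
matroid, which has rank $b_a$. Thus $W(\bar\gamma_a)$ is the reduced chain
complex, shifted up by one, of the proper part of a geometric lattice of rank
$b_a$. By Folkman's theorem its homology is concentrated in $q_a=b_a-1$. By
Whitney's broken circuit theorem the dimension of this homology is at most the
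number of bases of the matroid; see~\cite{Fo,Bj}. The bases are the complements
of the maximal forests. A connected skeleton of rank $\beta\geq2$ has at most
$3(\beta-1)$ edges. So each component of rank $\beta\geq1$ contributes a factor
at most $8^{\beta-1}$ to the number of bases.

\smallskip
\emph{The legs.} The complex $L_m$ is spanned by the placements of the labeled
legs on the skeleta, with differential (2). Several legs may occupy the same
point. It is a direct sum of tensor products over the components, so consider
$m$ legs on a single component $S$.

Suppose $S$ is not a circle. The placements are the cells of a decomposition of
$S^m$. The dimension $t$ of a cell is the number of occupied points inside the
edges. Each such point adds one vertex and one edge to the graph, of total degree
$-1$. So orienting the placement amounts to orienting the cell. The differential
splits an occupied point in two, or moves some legs from a vertex into an edge.
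This is the cellular coboundary. The homology is therefore $H^*(S)^{\otimes m}$,
as in~\cite{TW}. The vertices on $S$ have total defect $\delta(S)+m-t$. Hence a
tensor with $f$ factors from $H^0(S)$ has defect $\delta(S)+f$.

If $S$ is a circle, then $m\geq1$, and the placements with $t$ occupied points
are the $(t-1)$-cells of the quotient of $S^m$ by rotations. The projection to
this quotient is a trivial circle bundle. Integration along its fiber is an
$S_m$-equivariant surjection from $H^*(S)^{\otimes m}$ onto the homology of
$L_m$. The relation between $f$ and the defect is the same as before.

\smallskip
\emph{The forest.} The complex $F_m$ is spanned by forests with $m$ labeled leaves
and any number of external vertices, with differential (3). The complex of trees
with a fixed set of leaves has homology only in defect zero, where it is the
space of trivalent trees modulo the Jacobi relation~\cite{GK}. Choose any leaf as
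the root. Then this space is spanned by the \emph{caterpillars}, that is, the
trees of the left-normed brackets $[\dots[w_1,w_2],\dots,w_t]$ of the other
leaves.

\smallskip
Taking coinvariants for the relabeling of the legs turns the labels into colors.
We conclude that $H_{j,k}(\operatorname{gr}Y_r)$ is spanned by classes given by:
\begin{itemize}
\item $r$ skeleta, each with a basis vector of the homology of $W(\bar\gamma_a)$;
\item a trivalent forest, each leaf of which is either an external vertex or is
colored by a basis vector of some $H^*(\bar\gamma_a)$.
\end{itemize}
If $f$ leaves have colors from $H^0$, then $k=(b-r)+\delta+f$. In particular
\begin{equation}\label{e:k}
b\leq r+k,\qquad f\leq k.
\end{equation}

\section{Proof of Theorem~\ref{t:upper}}\label{s:count}

Fix $j\geq1$ and $r,k\leq2j$. Put $N=r+k+2$, so that $2\leq N\leq6j$. All implied
constants are absolute.

\subsection{Removing the order of the cores}
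We need to gain a factor $r!$. For this we encode the above classes by objects on
which $S_r$ acts freely.

Choose one skeleton in each isomorphism class. For each chosen skeleton
$\bar\gamma$ fix a basis of the homology of $W(\bar\gamma)$, and a basis of
$H^1(\bar\gamma)$ whose elements are supported on single components. Given $r$
skeleta, the \emph{colors} are a symbol $x$, which stands for external vertices,
and the basis vectors of the spaces $H^1(\bar\gamma_a)$. The color $x$ forms
block $0$, and the colors from $\bar\gamma_a$ form block $a$. A color together
with a non-empty word in the colors describes a caterpillar with a colored root.

\begin{definition}
A \emph{code} consists of the following data.

(1) A sequence of $r$ chosen skeleta of total rank $b\leq r+k$, each with a basis
vector of the homology of $W$.

(2) For each color, an ordered list of non-empty words, called \emph{leading}.
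There are at most $r$ leading words altogether.

(3) A multiset of pairs consisting of a color and a non-empty word.

The total length of all words must be $j-b+c$. Moreover, every block must be
\emph{accessible}. Here block $0$ is accessible, and so is every block that
occurs in a leading word listed at a color of an accessible block.
\end{definition}

\begin{lemma}\label{l:codes}
If $M$ is the number of codes, then
$$
\dim H_{j,k}(Y_r)^{S_r}\leq\frac{M}{r!}\sum_{f\leq k}\binom{2j}{f}.
$$
\end{lemma}

\begin{proof}
A code describes a colored forest with at most $2j$ leaves. Select at most $k$
leaves not colored by $x$. Replace the color of each of them by the generator of
$H^0$ of the component supporting that color.

We claim that the classes so obtained, after discarding those that do not belong
to $H_{j,k}(\operatorname{gr}Y_r)$, span this space. Take one of the spanning
classes of Section~\ref{s:Y}. Every component of a skeleton supports a color, so
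each $H^0$-color can be obtained by the above replacement. Every component of
the graph has an external vertex, so the trees connect all blocks to block $0$.
We may therefore choose at most $r$ trees one after another, each meeting a block
already reached and also a new block, until all blocks are reached. Root each of
these trees in a block reached earlier, and declare them leading. Root the other
trees arbitrarily, and expand all trees into caterpillars. By \eqref{e:j} and
\eqref{e:k} every term comes from a code. This proves the claim.

The group $S_r$ acts on the codes by permuting the skeleta and their blocks. This
agrees up to sign with its action on the classes. Suppose a permutation fixes a
code. If it fixes a block, it fixes each color in that block. It then fixes each
letter in the lists at those colors, and hence the blocks of these letters. By
accessibility it fixes all blocks. So the action is free. The coinvariants are
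spanned by the classes obtained from one code in each of the $M/r!$ orbits, and
\eqref{e:gr} finishes the proof.
\end{proof}

\subsection{Counting the codes}

\begin{lemma}\label{l:count}
One has $M\leq N^je^{O(\sqrt{jN})}$.
\end{lemma}

\begin{proof}
First fix the data (1), and put $n=j-b+c\leq j$. There are at most $N$ colors. Set
$$
y=\sqrt{6j/N}\geq1,\qquad \theta=\frac y{1+y},\qquad z=\frac\theta N\leq\frac12.
$$
Give each letter of a word the weight $z$. The non-empty words then have total
weight at most $\sum_{t\geq1}\theta^t=y$. The multisets (3) have total weight at
most
$$
\prod_{t\geq1}(1-z^t)^{-N^{t+1}}\leq\exp\Bigl(2\sum_{t\geq1}N^{t+1}z^t\Bigr)
=e^{2Ny}.
$$
If each leading word is given the extra weight $1/(2y)$, all lists at one color
have total weight at most $2$. There are at most $r$ leading words, so without
the extra weight the data (2) have total weight at most $(2y)^r2^N$. Thus the
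number of choices for (2) and (3) is at most
$$
z^{-n}(2y)^r2^Ne^{2Ny}\leq N^ne^{j/y}e^{2Ny}2^Ne^{2Ny}=N^ne^{O(\sqrt{jN})}.
$$

It remains to sum $N^{n-j}=N^{-(b-c)}$ over the data (1). A connected skeleton of
rank $\beta\geq2$ has fewer than $2\beta$ vertices. It can be specified by a
rooted plane spanning tree, a distribution of the $2\beta$ remaining half-edges
among the vertices, and a pairing of these half-edges. This gives at most
$e^{O(\beta)}(2\beta)^\beta$ possibilities. In rank one there is only the circle.
Including the factor $8^{\beta-1}$ from Section~\ref{s:Y}, a component of rank
$\beta$ accounts for at most $(C_1\beta)^{\beta-1}$ choices, with an absolute
constant $C_1\geq1$.

The number $b-c$ is the sum of $\beta-1$ over the components, and $\beta\leq N$.
Hence, once the ranks of the components are fixed, the sum of $N^{-(b-c)}$ is at
most $C_1^b$. For a given $b$ there are at most $3^b$ ways to list these ranks and
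divide the list into $r$ consecutive groups. Since $b\leq N$, the whole sum is
$e^{O(N)}$. This is $e^{O(\sqrt{jN})}$ because $N\leq6j$.
\end{proof}

\subsection{End of the proof}
For $1\leq k\leq2j$ we have
$\sum_{f\leq k}\binom{2j}f\leq(2ej/k)^k=e^{O(\sqrt{jk})}$, and for $k=0$ this sum
is $1$. Proposition~\ref{p:tower} and Lemmas~\ref{l:codes}, \ref{l:count} now give
\begin{equation}\label{e:sum}
h_{j,k}\leq\sum_{r=0}^{2j}e^{O(\sqrt{j(r+k+2)})}\,\frac{(r+k+2)^j}{r!}.
\end{equation}

Put $\lambda=j/\log j$ and $R=j/\sqrt{\log j}$. If $r>R$ and $j$ is large, then
$r!\geq\exp(\frac12j\sqrt{\log j})$. The corresponding term of \eqref{e:sum} is
at most
$$
j^je^{O(j)}\exp\bigl(-\tfrac12j\sqrt{\log j}\bigr)\leq(\lambda/e)^j.
$$

If $r\leq R$, then $\sqrt{j(r+k+2)}\leq\sqrt{jk}+o(j)$. Write $r=\rho\lambda$.
Uniformly in this range,
$$
\log r!\geq r\log j-r\log(ej/r)=\rho j-o(j).
$$
Since $\rho e^{-\rho}\leq1/e$, we get
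$$
\frac{(r+k+2)^j}{r!}\leq e^{o(j)}\bigl((k+2+\rho\lambda)e^{-\rho}\bigr)^j
\leq e^{o(j)}(k+\lambda/e)^j.
$$
Adding the $2j+1$ terms proves Theorem~\ref{t:upper}. \qed

\part{Euler characteristics and growth}

\section{Asymptotics of the Euler characteristics}\label{s:chi}

Let $\chi^\pi_{ij}$ be the Euler characteristic of $\pi_*(\hemb)\otimes\Q$ in
Hodge degree $i$ and complexity $j$. Put $\eta=(-1)^{d-1}$, and let $B_s$ be the
Bernoulli numbers, with $B_1=1/2$.

\begin{thm}\label{t:chi}
Let $1\leq i\leq j$ and $g=j-i+1$. Then, with an absolute implied constant,
\begin{equation}\label{e:chi}
\chi^\pi_{ij}=\eta^j\,\frac{(j-1)!\,B_g}{i!\,g!}
+O\Bigl(j^5e^g\bigl(6j/\sqrt g\bigr)^{g+1}\Bigr).
\end{equation}
In particular, as $j\to\infty$, uniformly over all $i\geq1$ for which $g$ is even
and $g\geq\log j$,
\begin{equation}\label{e:asym}
\chi^\pi_{ij}=(1+o(1))\,\eta^j(-1)^{g/2+1}\,\frac{2\,(j-1)!}{i!\,(2\pi)^g}.
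\end{equation}
\end{thm}

The Bernoulli number is the one that appears in Kontsevich's orbifold Euler
characteristic~\cite{Ko} and in Borinsky's theorem~\cite{Bo}. The point of
Theorem~\ref{t:chi} is its uniformity in the Hodge degree.

\subsection{The generating function}
Let $\mu$ be the M\"obius function, and put
$$
F_\ell(u)=\sum_{t|\ell}\mu(t)u^{\ell-\ell/t},\qquad
E_\ell(x)=\frac{x^\ell}{\ell}F_\ell(1/x),
$$
$$
S_a(y)=\frac1{a+1}\sum_{s=0}^a\binom{a+1}sB_sy^{a+1-s}.
$$
Thus $S_a(n)=1^a+\dots+n^a$ for positive integers $n$. Turchin's formula
\cite[Theorem~13.1, Section~14 and Lemma~16.1]{T} states that the logarithm of
$\prod_{i,j}(1-x^iu^j)^{-\chi^\pi_{ij}}$ is $\sum_{\ell\geq1}T_\ell(x,u)$, where
\begin{equation}\label{e:T}
T_\ell(x,u)=\sum_{a\geq1}\frac{S_a(E_\ell(x))}a
\Bigl(\frac{\eta\ell u^\ell}{F_\ell(u)}\Bigr)^a-E_\ell(x)\log F_\ell(u).
\end{equation}
By M\"obius inversion,
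\begin{equation}\label{e:mob}
\sum_{i,j}\chi^\pi_{ij}x^iu^j=\sum_{\ell,m\geq1}\frac{\mu(m)}m\,T_\ell(x^m,u^m).
\end{equation}

\subsection{Proof of Theorem~\ref{t:chi}}
The term $\ell=m=1$ of \eqref{e:mob} is $\sum_aS_a(x)(\eta u)^a/a$. Its
coefficient of $x^iu^j$ is the main term of \eqref{e:chi}. From now on let
$\ell m\geq2$. Write $F_\ell=1+f$. The polynomial $f$ has fewer than $\ell$
monomials, with coefficients $\pm1$ and exponents at least $\ell/2$.

The first summand of \eqref{e:T} is the sum over $a\geq1$ and $0\leq s\leq a$ of
$$
\frac{\eta^a\ell^{s-1}B_s}{a(a+1)}\binom{a+1}s\,x^{\ell(a+1-s)}u^{\ell a}\,
\bigl(1+f(1/x)\bigr)^{a+1-s}\bigl(1+f(u)\bigr)^{-a}.
$$
Expand the last two factors, and take the part of total degree $\nu$ in $f(1/x)$
and $f(u)$. The absolute values of its coefficients add up to at most
$\binom{2a+\nu}\nu\ell^\nu$. After the substitution $(x,u)\mapsto(x^m,u^m)$, it
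can contribute to $x^iu^j$ only if
$$
\ell ma\leq j\qquad\text{and}\qquad\ell m\,(s-1+\nu/2)\leq j-i=g-1.
$$
These inequalities imply $2s+\nu\leq g+1$ and $\ell\nu\leq2(g-1)+2\ell\leq4j$.
Using $|B_s|\leq s!$, we get
$$
\ell^s|B_s|\binom{a+1}s\leq(2j)^s,\qquad
\binom{2a+\nu}\nu\ell^\nu\leq\frac{(6j)^\nu}{\nu!}.
$$
Since $1/\nu!\leq e^gg^{-\nu}$ and $g\leq j$, the contribution is at most
$$
e^g(6j/g)^{s+\nu}g^s\leq e^g\bigl(6j/\sqrt g\bigr)^{g+1}.
$$
There are $O(j^5)$ possible tuples $(\ell,m,a,s,\nu)$.

In the second summand of \eqref{e:T} we have $\ell\geq2$. The polynomial $E_\ell$
has degree $\ell$, and the absolute values of its coefficients add up to at most
$1$. The term $E_\ell(x)f(u)^\nu/\nu$ contributes only if $m\nu\ell/2\leq j$ and
$\nu\ell/2-\ell\leq g$. Its contribution is then at most
$\ell^\nu\leq\ell^2(\ell^{2/\ell})^g\leq4j^2e^g$. There are $O(j^3)$ possible
triples $(\ell,m,\nu)$. This proves \eqref{e:chi}.

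For even $g$ one has $B_g/g!=(-1)^{g/2+1}\,2\zeta(g)/(2\pi)^g$. Also
$(j+1)!/i!=g!\binom{j+1}g\geq(j/e)^g$. So the main term is at least
$j^{-2}(j/2\pi e)^g$ in absolute value, and the relative error in \eqref{e:chi} is
$$
O\bigl(j^8(12\pi e^2/\sqrt g)^g\bigr).
$$
For $g\geq\log j$ we have $j^8\leq e^{8g}$, so this tends to zero uniformly. Since
$\zeta(g)\to1$, formula \eqref{e:asym} follows. \qed

\begin{remark}
For odd $d$ the sign of $\chi^\pi_{ij}$ is almost always $(-1)^i$ in the range
computed in~\cite{T}, and \cite[Section~16]{T} asks whether this persists. It
does not. In the range of \eqref{e:asym}, for fixed $j$, the sign changes every
time $i$ increases by two.
\end{remark}

\section{Factorial growth of the homology and homotopy of $\hemb$}\label{s:growth}

Assertion (b) of the Main Theorem is Theorem~\ref{t:upper}. We prove the others.

\begin{proof}[Proof of {\rm(a)}]
Apply \eqref{e:asym} with $i=1$ if $j$ is even, and with $i=2$ if $j$ is odd. In
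both cases $p_j\geq(2-o(1))(j-1)!/(2\pi)^j$. Theorem~\ref{t:T} gives
$p_j\leq h_j$. Summing Theorem~\ref{t:upper} over $k\leq2j$ gives
$h_j\leq j^je^{O(j)}$.
\end{proof}

\begin{proof}[Proof of {\rm(c)}]
Choose $\alpha>0$ with $\alpha e^{C\sqrt\alpha}<1/18$, where $C$ is the constant
of Theorem~\ref{t:upper}. For large $j$ and $k<\alpha j$, that theorem gives
$p_{j,k}\leq(j/18)^j$. For $k>17j/18$, Lemma~\ref{l:high} gives the same bound. On
the other hand, $p_j\geq j^{-1}(j/2\pi e)^j$ by (a). So the proportion in question
is at most $j(2j+1)(2\pi e/18)^j$, and $2\pi e<18$.
\end{proof}

To reach every degree in (d) we use products with a few fixed classes.

\begin{lemma}\label{l:mono}
There are finitely many linearly independent homogeneous classes in $H_*(P)$ and
a number $n_0$ such that every $n\geq n_0$ is the degree of a non-zero monomial in
these classes.
\end{lemma}

\begin{proof}
For both parities of $d$ there are non-zero classes $v$ and $w$ of defect zero and
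of degrees $2(d-3)$ and $3(d-3)$; see \cite[Section~11]{T}. The degree of $v$ is
even. Hence the monomials $v^a$ and $v^aw$ are non-zero, and they realize all
degrees $t(d-3)$ with $t\geq2$.

Conant, Costello, Turchin and Weed~\cite{CCTW} computed the two-loop part of
$H_*(P)$. For both parities of $d$ it is infinite-dimensional in defect one.
Choose $d-4$ independent classes there. The product of $s$ of them is non-zero
and has degree congruent to $s$ modulo $d-3$, for $0\leq s\leq d-4$. Multiplying
these products by the previous monomials proves the lemma.
\end{proof}

\begin{proof}[Proof of {\rm(d)}]
Classes of degree at most $n$ have complexity at most $n/(d-3)$. So the upper
bounds follow from (a).

For the lower bounds put $\kappa=d-2-\frac1{18}$ and
$j=\lfloor(n-n_0)/\kappa\rfloor$. By (a) and (c) there is a defect
$k\leq17j/18$ with $p_{j,k}\geq j^je^{-O(j)}$. These classes have degree
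$$
n'=j(d-3)+k\leq\kappa j\leq n-n_0.
$$
This proves the lower bound for $\pi_{\leq n}$. Now multiply them by a monomial of
degree $n-n'$ from Lemma~\ref{l:mono}. For large $j$ this monomial involves only
generators of complexity less than $j$. By Theorem~\ref{t:T} the products are
linearly independent in $H_n(\hemb,\Q)$.
\end{proof}

\section{What remains open}\label{s:open}

In a given complexity, (a) determines the rank up to an exponential factor. The
other results fall short of the best possible statements in three respects.

First, we do not determine the limit in (d), or show that it exists. The
denominators of the two bounds differ by $17/18$. For the homotopy we obtain only
a cumulative lower bound.

Second, Lemma~\ref{l:high} gives an exponential bound at a fixed distance from the
top degree. Its natural counterpart at the bottom would be
$h_{j,k}\leq(C(k+1))^j$, and in particular an exponential bound for Vassiliev
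invariants. Theorem~\ref{t:upper} proves this inequality for $k\geq j/\log j$. For
bounded $k$ we can neither prove nor disprove it. The obstacle is the terms with
$r$ near $j/\log j$ in \eqref{e:sum}.

Third, the main term of \eqref{e:chi} vanishes for odd $g\geq3$. So
Theorem~\ref{t:chi} gives no lower bound in those loop orders.

\end{document}
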